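\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Localization with non-summable hopping]{Localization for Random Operators on $\Z^d$ with Non-summable Power-law Hopping and Bounded Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove localization for the Anderson model on $\Z^d$, $d\geq2$, with the \textit{non-summable} hopping $|x|^{-r}$, for \textit{every} $0<r\leq d$, and a strong \textit{bounded} random potential. The proportion of localized states stays bounded away from zero as the disorder grows.
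\end{abstract}

\maketitle

\section{Introduction}
Anderson's argument for localization \cite{And58} requires the hopping on $\Z^d$ to decay faster than $|x|^{-d}$. For slower decay each site has infinitely many resonant partners, and one generally expects delocalization at every disorder \cite{Lev90}. Burin--Maksimov \cite{BM89} predicted that the isotropic hopping $|x|^{-3}$ on $\Z^3$ is an exception, because the medium screens it. Deng--Kravtsov--Shlyapnikov--Santos \cite{DKSS18} and Nosov--Khaymovich--Kravtsov \cite{NKK19} later found, numerically and heuristically, a duality for the hopping $|x|^{-r}$ with $r<d$: localized states typically decay like $|x|^{-(2d-r)}$.

The rigorous theory has been developed for \textit{summable} power laws. Aizenman--Molchanov \cite{AM93} proved localization at large disorder for $r>d$ by the fractional moment method. Shi \cite{Shi21} treated H\"older continuous distributions and large $r$ by multi-scale analysis (MSA). Recent progress is due to Jiang--Shi \cite{JS26a,JS26b}. We know of no published proof of localization for $r\leq d$ and $d\geq2$.

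In this paper we prove localization for all $0<r\leq d$ and $d\geq2$. If the density of the potential is smooth across its lower edge, the spectrum is pure point in an interval whose length is proportional to the disorder $\lambda$. Outside a set of density zero, the eigenfunctions obey the upper bound predicted by the duality. For the uniform distribution we obtain the same conclusions after removing a small proportion of the energies.

We first pass to an equivalent equation with a screened hopping, by the matrix inversion trick of \cite{NKK19}. This does not reduce the problem to \cite{AM93}. For $r=d$ the screened kernel is only bounded by $|x|^{-d}(\log|x|)^{-2}$, which lies in no $\ell^s$ with $s<1$. For $r<d$ its range diverges with $\lambda$. We therefore use the \textit{smoothness} of the kernel, in two steps.

The first step is a MSA in which the hopping is switched on one length scale at a time. At each scale we solve the equation only for sources that are smooth on that scale. The probabilistic induction is of the type in \cite{FS83,vDK89}, with a fixed ratio of lengths as in \cite{GK01}. Local inverses are patched together with polynomial bounds, as in \cite{BB13,Shi21}.

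The second step is a substitute for the Wegner estimate, namely a tail bound for $\langle f,Gf\rangle$ that does not depend on the size of the support of $f$. We deform the single-site distribution into the complex plane, as in \cite{CFS84}. The resulting complex product measure is controlled by a dimension-free inequality of Bernstein type, related to those in \cite{EI20}. For non-smooth densities we remove energies instead, as in \cite{Kru11}.

The paper is organized as follows. In \S2 we state the MSA (Theorem \ref{msa}) and the localization results (Theorems \ref{main} and \ref{main2}). Theorem \ref{msa} is proved in \S3, and its hypotheses are verified in \S4. Localization is deduced in \S5. The appendix contains the estimates on the screened kernel.

\section{Main Results}
\subsection{Random Operators with Non-summable Hopping}
Let $d\geq2$ and $0<r\leq d$, and let $|\cdot|$ be the Euclidean norm. Put
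\[
T(x)=|x|^{-r}\ \ (x\in\Z^d\setminus\{0\}),\qquad T(0)=0 .
\]
These are the Fourier coefficients of an integrable function $\widehat T$ on the torus, which is bounded below but not above (see the appendix). We also write $T$ for the self-adjoint Fourier multiplier with symbol $\widehat T$.

Let $\{V_x\}_{x\in\Z^d}$ be \textit{i.i.d.} random variables with a compactly supported density $\rho$, normalized by $\inf\operatorname{supp}\rho=0$. We study
\begin{align*}
H=T+\lambda V\quad\text{on }\ell^2(\Z^d),\qquad\lambda\gg1 .
\end{align*}

Write the energy as $E=\lambda e$. Given a parameter $h>0$, put $m=h/\lambda$ and
\begin{align}\label{KD}
v_x=h(V_x-e),\qquad D=\frac{v}{1-v},\qquad K=\frac{mT}{1+mT}.
\end{align}
Then $m(H-E)=mT+v$. We will work with $D+K$, which formally equals $(1+mT)^{-1}(mT+v)(1-v)^{-1}$. Here $D$ is diagonal and $K$ is a bounded convolution operator, with kernel $K(x)$.

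\subsection{Sobolev Norms and the Decomposition of the Hopping}
Fix
\[
b=100,\quad R_j=b^{2j},\quad N=2d+1,\quad p=20d,\quad q=25d+3,\quad M=4q+2 .
\]
Let $\Lambda_\ell(y)=\{x\in\Z^d:|x-y|_\infty\leq\ell\}$ and $\Lambda_\ell=\Lambda_\ell(0)$. We write $\nabla^\beta$ for iterated forward differences.

\begin{defn}
For $j\geq0$, a function $f$ on $\Z^d$ and a finite matrix $G$ (extended by zero), define
\[
\|f\|_{(j)}=\sum_{|\beta|\leq N}R_j^{|\beta|}\|\nabla^\beta f\|_{\ell^1},\qquad
[G]_j=R_j^d\sup_{\|f\|_{(j)},\|u\|_{(j)}\leq1}|\langle u,Gf\rangle| .
\]
\end{defn}
Clearly $\|f\|_{(j)}\leq\|f\|_{(j+1)}\leq b^{2N}\|f\|_{(j)}$. The symbol $\|\cdot\|$ is reserved for the $\ell^2$ norm and the corresponding operator norm.

Given $0<\gamma\leq1/4$, choose an even $\phi\in C_c^\infty((-1,1)^d)$ with $0\leq\phi\leq1$ and $\phi=1$ near $0$, such that $\phi(x)=\int e^{ik\cdot x}\check\phi(k)dk$ with $\int|\check\phi|\leq1+\gamma/4$.\footnote{Convolve the indicator of $[-\frac14-2\epsilon,\frac14+2\epsilon]^d$, the normalized indicator of $[-\frac14,\frac14]^d$, and a mollifier supported in $[-\epsilon,\epsilon]^d$. Plancherel's theorem gives $\int|\check\phi|\leq(1+8\epsilon)^{d/2}$.} Define
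\[
K_{\leq j}(x)=K(x)\phi(x/R_j),\quad K_{\leq-1}=0,\quad K_j=K_{\leq j}-K_{\leq j-1},\quad A_j=D+K_{\leq j}.
\]
The size of the $j$-th piece is measured by
\[
\tau_j=\sum_{|\beta|\leq N}R_j^{|\beta|}\|\nabla^\beta K_j\|_{(j)} .
\]

\subsection{Green's Functions Estimate}
Let $L_0$ be a power of $b$, and let $\mathcal S=\{L_0b^n:n\geq0\}$. For $j\geq0$ and $L\in\mathcal S$ we write $\ell=LR_j$ and $\ell'=\ell/b$.

\begin{defn}
A site $y$ is $(j,L)$-\textbf{good} if for every real $f$ supported in $\Lambda_\ell(y)$ there are real $\varphi,g$ supported in $\Lambda_{2\ell}(y)$ with
\[
f=A_j\varphi+g,\qquad\|g\|_{(j)}\leq L^{-M}\|f\|_{(j)} .
\]
Otherwise $y$ is $(j,L)$-\textbf{bad}.
\end{defn}
This is a semi-algebraic condition on the variables $D_x$, $x\in\Lambda_{2\ell}(y)$.

Fix a smooth $\vartheta:\R^d\to[0,\pi/2]$ equal to $0$ on $[-6,6]^d$ and to $\pi/2$ outside $[-7,7]^d$. Put
\[
\chi(x)=\cos\vartheta((x-y)/\ell'),\qquad\widetilde K=\chi K_j\chi .
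\]
Let $G$ and $\widetilde G$ be the inverses of the restrictions of $A_{j-1}$ and $A_{j-1}+\widetilde K$ to $\Lambda_{2\ell}(y)$. They exist almost surely, since $D_x$ has a density. Set
\[
\Gamma_{j,L}(y)=\tau_jL^{2d+1}\max\{[G]_j,[\widetilde G]_j\}.
\]

\begin{thm}\label{msa}
There is $\underline L=\underline L(d)$ with the following property. Let $L_0\geq\underline L$, fix $e\in\R$, and assume that for all $j\geq0$,
\begin{itemize}
\item[(\textbf{P1})] $\PP(\Gamma_{j,L_0}(0)>L_0^{-M-1})\leq L_0^{-p-1}$,
\item[(\textbf{P2})] $\PP(\Gamma_{j,L}(0)>L^{q})\leq L^{-p-1}$ for all $L\in\mathcal S$ with $L>L_0$.
\end{itemize}
Then $\PP(0\text{ is }(j,L)\text{-}{\bf bad})\leq L^{-p}$ for all $j\geq0$ and $L\in\mathcal S$.
\end{thm}

\subsection{Localization}
We say that $\psi\in\ell^2(\Z^d)$ has \textit{dual decay} if
\begin{itemize}
\item $\sum_x|x|^{2\alpha}|\psi(x)|^2<\infty$ for all $0\leq\alpha<d-r$;
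\item for each $\varepsilon>0$ we have $|\psi(x)|\leq|x|^{-(2d-r)+\varepsilon}$ for all $x$ outside a set of density zero in $\Z^d$.
\end{itemize}
We say that $H$ is \textit{localized in} a Borel set $S\subset\R$ if, almost surely, the restriction of $H$ to its spectral subspace for $S$ has simple pure point spectrum and all its eigenfunctions have dual decay.

\begin{thm}\label{main}
Let $d\geq2$ and $0<r\leq d$. Assume that $\rho$, extended by zero, is $C^{11}$ in a neighborhood of $0$. Then there are $e_*>0$ and $\lambda_0>0$, depending only on $\rho,r,d$, such that $H$ is localized in $(-\infty,e_*\lambda]$ for all $\lambda\geq\lambda_0$.
\end{thm}

\begin{rem}
As $\lambda\to\infty$ we have $H/\lambda\to V$ in the strong resolvent sense. Hence the density of states of $(-\infty,e_*\lambda]$ tends to $\PP(V_0\leq e_*)>0$. The theorem includes the hopping $|x|^{-3}$ and the Coulomb hopping $|x|^{-1}$ on $\Z^3$.
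\end{rem}

The next result needs no smoothness. Let $\mathfrak g(z)=\E(V_0-z)^{-1}$ for $\operatorname{Im}z>0$, so that $0<\arg\mathfrak g(z)<\pi$.

\begin{thm}\label{main2}
Let $d\geq2$ and $0<r\leq d$. Let $I=[e_0-\eta,e_0+\eta]$ and $z=e_0+i\eta$, where $\eta>0$. There are deterministic Borel sets $\mathcal E_\lambda\subset I$ such that $H$ is localized in $\lambda\mathcal E_\lambda$ and
\[
\limsup_{\lambda\to\infty}|I\setminus\mathcal E_\lambda|\leq C(d,r)\,|I|\arg\mathfrak g(z).
\]
\end{thm}

\begin{rem}
For the uniform distribution on $[0,1]$ and $I=[0,\delta]$ we have $\arg\mathfrak g(z)=O(1/\log\delta^{-1})$ as $\delta\to0$. By Wegner's bound on the density of states, for large $\lambda$ a proportion at least $1-C/\log\delta^{-1}$ of the states in $[0,\delta\lambda]$ is localized.
\end{rem}

\begin{rem}
We do not prove localization in the whole band, dynamical localization, or a lower bound on the eigenfunctions matching the exponent $2d-r$.
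\end{rem}

\section{Proof of Theorem \ref{msa}}
In this section $C$ depends only on $d$. We use without comment that $\|\cdot\|_{(j)}$ changes by at most a factor $C$ under multiplication by a cutoff which is smooth on a scale at least $R_j$.

\begin{lem}\label{pair}
Let $G$ be any matrix on $\Lambda_{2\ell}(y)$, where $\ell=LR_j$, and let $n\geq j$. Then
\begin{align}
\label{pair1}|\langle u,Gf\rangle|&\leq CL^dR_n^{-d}[G]_j\|u\|_{(n)}\|f\|_{(j)},\\
\label{pair2}\|K_nGf\|_{(n)}&\leq C\tau_nL^{2d}[G]_j\|f\|_{(j)}.
\end{align}
\end{lem}
\begin{proof}
Let $\chi_0$ be a cutoff on scale $\ell$, equal to $1$ on $\Lambda_{2\ell}(y)$ and supported in $\Lambda_{3\ell}(y)$. For $|\beta|\leq d$ we have
\[
\|\nabla^\beta u\|_\infty\leq\|\nabla_1\cdots\nabla_d\nabla^\beta u\|_{\ell^1}\leq R_n^{-d-|\beta|}\|u\|_{(n)}.
\]
For $d<|\beta|\leq N$ we have $R_j^{|\beta|}\|\nabla^\beta u\|_{\ell^1}\leq(R_j/R_n)^d\|u\|_{(n)}$. Thus $\|\chi_0u\|_{(j)}\leq CL^d(R_j/R_n)^d\|u\|_{(n)}$, which gives \eqref{pair1}.

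For \eqref{pair2}, apply \eqref{pair1} to $u=\nabla^\beta K_n(x-\cdot)$ and sum over $x$. At most $CL^dR_n^d$ sites $x$ contribute.
\end{proof}

In particular, if $\underline L$ is large, the operators $K_jG$, $\widetilde KG$ and $\widetilde K\widetilde G$ of \S2.3 have norm at most $\Gamma_{j,L}(y)$ with respect to $\|\cdot\|_{(j)}$.

\medskip
{\bf Deterministic part}

Fix $j\geq0$ and $L\in\mathcal S$. Note that
\[
\ell'=(L/b)R_j=(bL)R_{j-1}\quad(j\geq1).
\]
So $(j,L/b)$-goodness and $(j-1,bL)$-goodness both concern sources in cubes of radius $\ell'$. Let $\{\zeta_x\}_{x\in\ell'\Z^d}$ be a smooth partition of unity on scale $\ell'$, with $\zeta_x$ supported in $\Lambda_{\ell'}(x)$. Then
\[
\sum_x\|\zeta_xf\|_{(i)}\leq C\|f\|_{(i)}\qquad(i\leq j).
\]
Put $\mathcal G=\ell'\Z^d\cap\Lambda_{2\ell}$, so that $\#\mathcal G\leq(5b)^d$.

\begin{lem}[\textbf{Coupling Lemma}]\label{coup}
Assume that $j=0$, or that every point of $\mathcal G$ is $(j-1,bL)$-\textbf{good}. Assume also one of the following:
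\begin{itemize}
\item[(a)] $\Gamma_{j,L}(0)\leq L^{-M-1}$;
\item[(b)] $L>L_0$, $\Gamma_{j,L}(y)\leq L^q$ for all $y\in\mathcal G$, and any two $(j,L/b)$-\textbf{bad} points of $\mathcal G$ are at $|\cdot|_\infty$-distance at most $4\ell'$.
\end{itemize}
If $\underline L$ is large, then $0$ is $(j,L)$-\textbf{good}.
\end{lem}

\begin{proof}
{\bf Step 1: The previous level.} We claim that every $f$ supported in $\Lambda_{3\ell/2}$ can be written as
\begin{align}\label{prev}
f=A_{j-1}\varphi+g,\qquad\|g\|_{(j)}\leq L^{-2M}\|f\|_{(j)},
\end{align}
with $\varphi,g$ supported within distance $9\ell'$ of $\operatorname{supp}f$.

For $j=0$ take $\varphi=D^{-1}f$. For $j\geq1$, apply $(j-1,bL)$-goodness to each $\zeta_xf$ and add up. The remainder has $\|\cdot\|_{(j-1)}$ norm at most $C(bL)^{-M}\|f\|_{(j-1)}$, and the support grows by at most $3\ell'$. Doing this three times gives \eqref{prev}.

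{\bf Step 2: Case (a).} Let $f$ be supported in $\Lambda_\ell$ and take $\varphi,g$ from \eqref{prev}. Since $\varphi$ is supported in $\Lambda_{2\ell}$, we have $\varphi=G(f-g)$. Hence $f=A_j\varphi+(g-K_j\varphi)$, and
\[
\|g-K_j\varphi\|_{(j)}\leq(L^{-2M}+2L^{-M-1})\|f\|_{(j)}\leq L^{-M}\|f\|_{(j)}.
\]
All supports lie in $\Lambda_{2\ell}$.

{\bf Step 3: Case (b), reduction on bad sites.} In the rest of the proof ``good'' and ``bad'' refer to $(j,L/b)$. Choose $y\in\mathcal G$ such that all bad points of $\mathcal G$ lie in $\Lambda_{4\ell'}(y)$. We use $\widetilde K,G,\widetilde G$ and $\Gamma=\Gamma_{j,L}(y)$ with this center.

Let $f$ be supported in $\Lambda_\varrho$, where $\varrho\leq\ell+25\ell'$, and put $f_B=\sum_{x\ \mathrm{bad}}\zeta_xf$. Suppose $f_B\neq0$; otherwise we take $\varphi=g_1=g_2=0$ below. Then $|y|_\infty\leq\varrho+5\ell'$. The function
\[
\sigma=f_B-\widetilde K\widetilde Gf_B
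\]
is supported in $\Lambda_{7\ell'}(y)\subset\Lambda_{3\ell/2}$. It satisfies $G\sigma=\widetilde Gf_B$ and $\|\sigma\|_{(j)}\leq C(1+\Gamma)\|f\|_{(j)}$.

By \eqref{prev}, $\sigma=A_{j-1}\varphi+g$ with $\varphi,g$ supported in $\Lambda_{16\ell'}(y)$. Hence $\varphi=G(\sigma-g)$, and therefore $\sigma+\widetilde K\varphi=f_B-\widetilde KGg$. It follows that
\[
f_B=A_j\varphi+g_1+g_2,\qquad g_1=-(K_j-\widetilde K)\varphi,\quad g_2=g+\widetilde KGg .
\]
Both $g_1$ and $g_2$ are supported in $\Lambda_{17\ell'}(y)$, and
\[
\|g_1\|_{(j)}\leq CL^{2q}\|f\|_{(j)},\qquad\|g_2\|_{(j)}\leq CL^{2q-2M}\|f\|_{(j)} .
\]
Moreover $g_1$ vanishes on $\Lambda_{5\ell'}(y)$, because $\chi=1$ on $\Lambda_{6\ell'}(y)$ and $K_j$ has range at most $R_j\leq\ell'$.

{\bf Step 4: Case (b), reduction on good sites.} By the last remark,
\[
f-f_B+g_1=\sum_{x\ \mathrm{good}}\zeta_x(f+g_1).
\]
Apply goodness to each term. Together with Step 3, this gives $f=A_j\varphi'+g'$ with $\varphi',g'$ supported in $\Lambda_{\varrho+25\ell'}$ and
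\[
\|g'\|_{(j)}\leq CL^{2q-M}\|f\|_{(j)}\leq L^{-M/2}\|f\|_{(j)} .
\]
We use this first for $f$ with $\varrho=\ell$, and then for $g'$ with $\varrho=\ell+25\ell'$. Since $\ell+50\ell'\leq2\ell$, the origin is $(j,L)$-good.
\end{proof}

{\bf Probabilistic part}

\begin{proof}[\bf Proof of Theorem \ref{msa}]
We use induction on $j$ and, for fixed $j$, induction on $L$. The first hypothesis of Lemma \ref{coup} fails with probability at most $(5b)^d(bL)^{-p}\leq L^{-p}/3$.

For $L=L_0$ we conclude from (a) and (\textbf{P1}). Let $L>L_0$. Two sites at distance more than $4\ell'$ are $(j,L/b)$-bad independently. By (\textbf{P2}) and translation invariance, (b) fails with probability at most
\[
(5b)^{2d}(L/b)^{-2p}+(5b)^dL^{-p-1}\leq 2L^{-p}/3,
\]
provided $\underline L$ is large.
\end{proof}

\section{Validity of (\textbf{P1}) and (\textbf{P2})}
We call $K'$ \textit{admissible} (for $j,L,y$) if it is the restriction to $\Lambda=\Lambda_{2\ell}(y)$ of one of
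\[
K_{\leq j-1},\qquad K_{\leq j},\qquad K_{\leq j-1}+\widetilde K .
\]
We call $f$ \textit{flat} if it is supported in $\Lambda$ and $|f|\leq|\Lambda|^{-1/2}$. From now on $L_0\geq\underline L$ is also large enough for Lemma \ref{kernel}, and $m$ is small. In particular every admissible $K'$ satisfies $\|K'-\frac12\|\leq\frac12+\gamma$, and its columns have $\ell^2$ norm at most $\|K\|_{\ell^2}$.

\subsection{Reduction to Flat Vectors}
For a matrix $G$ on $\Lambda$ put $Z_j(G)=\sup\{\|Gf\|:\|f\|_{(j)}\leq1\}$.

\begin{lem}\label{flat}
Let $G$ be a random matrix on $\Lambda$ under a probability measure $\MM$, and let $t_1\geq0$.
\begin{itemize}
\item[(i)] If $\MM(|\langle f,Gf\rangle|>t)\leq\kappa/t$ for all flat $f$ and all $t>t_1$, then $\MM([G]_j>CL^dt)\leq C\kappa L^{2d}/t$ for $t>t_1$.
\item[(ii)] If $\MM(\|Gf\|>t|\Lambda|^{1/2})\leq\kappa/t$ for all flat $f$ and all $t>0$, then $\MM(Z_j(G)>t)\leq C\kappa L^{2d}/t$ for $t>0$.
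\end{itemize}
\end{lem}
\begin{proof}
Let $\chi_0$ be as in Lemma \ref{pair}. Expand $\chi_0f$ in the characters $\epsilon_k(x)=e^{ik\cdot x}$ of the discrete torus of side $P=6\ell+1$, with $k\in[-\pi,\pi]^d$. On $\Lambda$ this gives
\[
f=P^{-d}\sum_ka_k\epsilon_k,\qquad|a_k|\leq Cc_k\|f\|_{(j)},\quad c_k=(1+R_j|k|)^{-N}.
\]
Since $N>2d$, we have $\sum_kc_k^{1/2}\leq CL^d$.

By polarization, $\langle\epsilon_k,G\epsilon_{k'}\rangle/|\Lambda|$ is a sum of four terms $\langle f,Gf\rangle$ with $f$ flat, multiplied by unimodular factors. So outside a set of measure $C\kappa L^{2d}/t$,
\[
|\langle\epsilon_k,G\epsilon_{k'}\rangle|\leq4t|\Lambda|(c_kc_{k'})^{-1/2}\quad\text{for all }k,k'.
\]
Then $[G]_j\leq CR_j^dP^{-2d}L^{2d}|\Lambda|t\leq CL^dt$, which proves (i).

Similarly, outside a set of measure $C\kappa L^d/t$ we have $\|G\epsilon_k\|\leq t|\Lambda|c_k^{-1/2}$ for all $k$. Then $Z_j(G)\leq CL^dt$, which proves (ii).
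\end{proof}

At complex energies we use the following homogenization estimate.

\begin{lem}\label{hom}
Let $\{w_x\}_{x\in\Lambda}$ be i.i.d.\ nonzero complex variables with $|w_x|\leq B$ and with mean $\bar w$, $|\bar w|\leq1/6$. Let $Q$ be a deterministic matrix with $\|Q\|\leq3$ whose columns have norm at most $\beta$. If $G=(w^{-1}+Q)^{-1}$ always has norm at most $B$, then for flat $f$,
\[
\E|\langle f,Gf\rangle|\leq2|\bar w|+2B|\Lambda|^{-1/2}+2B^2\beta .
\]
\end{lem}
\begin{proof}
The vector $u=(1+\bar wQ)^{-1}f$ is deterministic and $\|u\|\leq2$. From $G=(1-GQ)w$ we get
\[
Gf=\bar wu+(1-GQ)(w-\bar w)u .
\]
By independence, $\E|\langle f,(w-\bar w)u\rangle|^2\leq4B^2/|\Lambda|$ and $\E\|Q(w-\bar w)u\|^2\leq4B^2\beta^2$.
\end{proof}

\subsection{A Dimension-free Bound at Fixed Energy}
We say that a function on a product space $S^\Lambda$ has \textit{degree} at most $n$ if it is a sum of bounded measurable functions, each depending on at most $n$ coordinates.

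\begin{lem}\label{bern}
Let $\nu$ be a complex measure on $S$ with $\nu(S)=1$ and total variation $\|\nu\|\leq\cosh s$, where $0\leq s\leq1$. Let $U=\sum_{n\geq0}U_n$, where $U_n$ has degree at most $n$ and $\sum_ne^n\sup|U_n|\leq B$. Then
\[
\Big|\int U\,d\nu^{\otimes\Lambda}\Big|\leq(\sup|U|)^{1-s}B^s .
\]
\end{lem}
\begin{proof}
Since $\sup|U|\leq B$, we may assume $\|\nu\|=\cosh s$ and $s>0$. Write $d\nu=\xi^2d|\nu|$ with $|\xi|=1$. Because $\int\xi^2d|\nu|=1$, we have
\[
\xi=\xi_1\cosh(s/2)+i\xi_2\sinh(s/2)
\]
with $\xi_1,\xi_2$ real and orthonormal in $L^2(|\nu|)$. For complex $\theta$ put
\[
d\nu_\theta=\big(\xi_1\cos(\theta/2)+\xi_2\sin(\theta/2)\big)^2d|\nu| .
\]
Each $\nu_\theta$ has mass one. It is a probability measure for real $\theta$, and $\nu_{is}=\nu$.

Therefore $\int U_n\,d\nu_\theta^{\otimes\Lambda}$ is a trigonometric polynomial in $\theta$ of degree at most $n$, bounded by $\sup|U_n|$ on $\R$. So it is bounded by $e^{n|\operatorname{Im}\theta|}\sup|U_n|$ everywhere. Consequently $\int U\,d\nu_\theta^{\otimes\Lambda}$ is analytic and bounded by $B$ in the strip $0\leq\operatorname{Im}\theta\leq1$, and it is bounded by $\sup|U|$ on $\R$. The three lines theorem at $\theta=is$ finishes the proof.
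\end{proof}

\begin{lem}\label{avg}
There is an absolute constant $c_0>0$ with the following property. Let $0<\gamma\leq1/4$. Suppose that the real i.i.d.\ variables $D_x$, $x\in\Lambda$, have law $\rho_1(u)du+\mu_2$, where
\begin{itemize}
\item $\rho_1\geq0$ is supported in $[-1,1]$ and $\epsilon:=\|\rho_1\|_{C^6(\R)}\leq c_0\gamma^4$;
\item $\mu_2\geq0$ is carried by $\{u:|u+\frac12|\geq\frac12+2\gamma\}$.
\end{itemize}
Let $K'$ and $W$ be deterministic self-adjoint matrices with $\|K'-\frac12\|\leq\frac12+\gamma$ and $0\leq W\leq1$. Put $\mathcal R(t)=(D+K'-iW-it)^{-1}$. Then for $t,t'\in(0,1]$,
\[
\|\E\mathcal R(t)\|\leq C_\gamma,\qquad\|\E\mathcal R(t)-\E\mathcal R(t')\|\leq C_\gamma|t-t'|,
\]
where $C_\gamma$ depends only on $\gamma$.
\end{lem}

\begin{proof}
Let $Q=K'-iW$, so that $\|Q\|\leq3$, and let $X=20\mathcal R(20)$. The Taylor series of the resolvent is
\[
\mathcal R(t)=\tfrac1{20}\sum_{k\geq0}(-i)^k(1-t/20)^kX^{k+1}.
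\]
So it suffices to prove $\|\E X^k\|\leq C_\gamma k^{-3}$.

Fix unit vectors $f,f'$ and put $U=\langle f,X^kf'\rangle$. This is an analytic function of $D$, bounded by $1$ on the product of the closed lower half-planes. There we may expand
\[
X=20\sum_{n\geq0}\big(-(D-20i)^{-1}Q\big)^n(D-20i)^{-1}.
\]
The $n$-th term has degree at most $n+1$ and norm at most $(3/20)^n$. Since $\sum_ne^{n+1}(3/20)^n\leq5$, Lemma \ref{bern} applies to $U$ with $B=5^k$.

{\bf Step 1: Deformation of the law.} Let $0<y\leq1$ and $p_t=\sum_{n\leq5}\frac{(-it)^n}{n!}\rho_1^{(n)}$. For $F$ analytic near the closed lower half-plane, integration by parts gives
\[
\frac d{dt}\int F(u-it)p_t(u)du=i\frac{(-it)^5}{5!}\int F(u-it)\rho_1^{(6)}(u)du .
\]
Integrate over $0\leq t\leq y$ and use the result in each variable $D_x$. We obtain
\[
\E U=\int U\,d(\nu+\nu')^{\otimes\Lambda}.
\]
Here $\nu$ is the sum of $\mu_2$ and the measure $p_y(u)du$ placed on the line $\R-iy$. The measure $\nu'$ is carried by the closed lower half-plane, has mass zero, and satisfies $\|\nu'\|\leq\epsilon y^6$. The measure $\nu$ has mass one.

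Since $\rho_1\geq0$ on $\R$, we have $(\rho_1')^2\leq2\epsilon\rho_1$. Hence $|\rho_1-iy\rho_1'|\leq\rho_1+\epsilon y^2$, and $\|\nu\|\leq1+C\epsilon y^2$. It follows that, for an absolute constant $C_1$,
\begin{align}\label{tv}
\|\nu+\zeta\nu'\|\leq\cosh s\quad\text{for }|\zeta|\leq y^{-4},\qquad s=C_1\sqrt\epsilon\,y .
\end{align}

{\bf Step 2: Damping.} Suppose that each $D_x$ lies either on $\R-iy$ or in the set carrying $\mu_2$. Let $P$ be the projection onto the sites of the first kind, and let $A=D+Q$. Estimating $(1-P)A\psi$ from below, we get
\[
\|A\psi\|\geq(\tfrac12+2\gamma)(\|\psi\|-\|P\psi\|)-(\tfrac12+\gamma)\|\psi\|-\|W\psi\| .
\]
So $\gamma^2\|\psi\|^2\leq3(\|A\psi\|^2+\|P\psi\|^2+\langle\psi,W\psi\rangle)$. Therefore
\begin{align*}
\|(A-20i)\psi\|^2&=\|A\psi\|^2+400\|\psi\|^2+40\big(y\|P\psi\|^2+\langle\psi,W\psi\rangle\big)\\
&\geq(400+\gamma^2y/3)\|\psi\|^2 .
\end{align*}
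Thus $|U|\leq e^{-cyk}$ on a set carrying $\nu^{\otimes\Lambda}$, where $c=\gamma^2/3000$.

{\bf Step 3: Completion of the proof.} Choose $c_0$ so small that $s\leq1/4$ and $s\log5\leq cy/8$. Consider the polynomial $\Psi(\zeta)=\int U\,d(\nu+\zeta\nu')^{\otimes\Lambda}$. By Lemma \ref{bern}, \eqref{tv} and Step 2,
\[
|\Psi(0)|\leq e^{-cyk/2},\qquad|\Psi(\zeta)|\leq e^{cyk/8}\quad(|\zeta|\leq y^{-4}).
\]
The Schwarz lemma now gives
\[
|\E U|=|\Psi(1)|\leq e^{-cyk/2}+2y^4e^{cyk/8}.
\]
For large $k$ take $y=6\log k/(ck)$. This yields $|\E U|\leq C_\gamma k^{-3}$.
\end{proof}

\begin{thm}[{\bf Smooth densities}]\label{smooth}
Let $\rho$ be as in Theorem \ref{main}, and let $h=\E V_0^{-1}$. One can choose $\gamma$, $L_0$, $e_*>0$ and $\lambda_0$ so that {\rm(\textbf{P1})} and {\rm(\textbf{P2})} hold for all $|e|\leq e_*$ and all $\lambda\geq\lambda_0$.
\end{thm}

\begin{proof}
{\bf Step 1: The law of $D$.} Near $0$ we have $|\rho^{(n)}(u)|\leq C|u|^{11-n}$ for $n\leq 11$. In particular $h<\infty$. Let $\delta>0$ be small and $|e|\leq\delta/2$. Write $\rho=\theta\rho+(1-\theta)\rho$, where $\theta$ is a cutoff on scale $\delta$, equal to $1$ on $(-\infty,\delta]$ and to $0$ on $[2\delta,\infty)$.

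The map $V_x\mapsto D_x$ is a diffeomorphism near $0$, uniformly in $e$. So it sends $\theta\rho$ to a density $\rho_1$ with $\|\rho_1\|_{C^6}\leq C\delta^5$. If $V_x\geq\delta$, then $v_x\geq h\delta/2$ and
\[
|D_x+\tfrac12|\geq\tfrac12+\min(v_x,1/v_x)\geq\tfrac12+h\delta/2 ,
\]
because $v_x$ is bounded and $\delta$ is small. Put $\gamma=h\delta/4$. We fix $\delta$ so small that the hypotheses of Lemma \ref{avg} hold. This fixes $\gamma$ and $\phi$, and then we fix $L_0$. By Lemma \ref{kernel}, $\sup_j\tau_j\leq C_2$ with $C_2$ independent of $\lambda$.

{\bf Step 2: A tail bound.} Let $K'$ be admissible, let $f$ be flat, and put $F=\langle f,(D+K')^{-1}f\rangle$. Apply Lemma \ref{avg} with $W=s\langle f,\cdot\rangle f$, where $0<s\leq1$. As $t\downarrow0$, the quantity $\langle f,\mathcal R(t)f\rangle$ is bounded by $1/s$ and converges almost surely to $F/(1-isF)$. Taking imaginary parts, we get
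\begin{align}\label{tail0}
\E\frac{sF^2}{1+s^2F^2}\leq\kappa_j:=\sup\lim_{t\downarrow0}|\E\langle f,\mathcal R(t)f\rangle|\leq C_\gamma .
\end{align}
The supremum is over $|e|\leq e_*$, $s$, $L$, $y$, $K'$ and $f$, where $e_*\leq\delta/2$ is chosen in the next step. With $s=\min(1,1/t)$, \eqref{tail0} gives
\begin{align}\label{tail}
\PP(|F|>t)\leq2\kappa_j/\min(t,t^2).
\end{align}

{\bf Step 3: Smallness.} Let $\kappa>0$ be small. At $e=0$ the variable $1/D_x=1/v_x-1$ is integrable and has mean zero. By dominated convergence we can fix $t\leq\kappa/C_\gamma$ such that $|\E(D_x-it)^{-1}|\leq\kappa/2$ at $e=0$. We then fix $e_*$ such that $|\E(D_x-it)^{-1}|\leq\kappa$ for $|e|\leq e_*$.

Apply Lemma \ref{hom} with $w=(D-it)^{-1}$, $Q=K'-iW$ and $B=1/t$. Together with the Lipschitz bound of Lemma \ref{avg}, it gives
\[
\kappa_j\leq3\kappa+Ct^{-2}\big(R_j^{-d/2}+\|K\|_{\ell^2}\big).
\]
By Lemma \ref{kernel}, $\|K\|_{\ell^2}\to0$ as $\lambda\to\infty$. So $\kappa_j\leq4\kappa$ when $j\geq j_*$ and $\lambda$ is large, where $j_*$ is independent of $\lambda$. For $j<j_*$ we use $\kappa_j\leq C_\gamma$ and the fact that $\tau_j\to0$ as $\lambda\to\infty$. Hence
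\[
\sup_j\tau_j\kappa_j\leq4C_2\kappa\qquad(\lambda\geq\lambda_0).
\]

{\bf Step 4: Conclusion.} Let $t_L=L_0^{-M-1}$ if $L=L_0$, and $t_L=L^q$ if $L>L_0$. We apply Lemma \ref{flat}(i) with $t=t_L/(C\tau_jL^{3d+1})$. This $t$ is bounded below by a positive constant independent of $j,L,\lambda,\kappa$. So \eqref{tail} gives
\[
\PP(\Gamma_{j,L}(0)>t_L)\leq C_3\tau_j\kappa_jL^{5d+1}/t_L ,
\]
with $C_3$ independent of $j,L,\lambda,\kappa$. Since $q=p+5d+3$, the right side is at most $L^{-p-1}$ for all $j$ and $L$, provided $\kappa$ was chosen small enough.
\end{proof}

\subsection{Bounds on Average over the Energy}
Fix $h>0$, $I=[e_0-\eta,e_0+\eta]$ and $z=e_0+i\eta$. Let $\MM$ be the product of $\PP$ and normalized Lebesgue measure on $I$. For admissible $K'$ and flat $f$ write
\[
G(e)=(D+K')^{-1}=(1-v)\big(v+K'(1-v)\big)^{-1},\qquad F(e)=\langle f,G(e)f\rangle .
\]
We have $\operatorname{Im}D_x<0$ when $\operatorname{Im}e>0$. So $F$ is a rational Herglotz function of $e$ with at most $|\Lambda|$ poles. Moreover $\|G(z)\|\leq B$ and $|D_x(z)^{-1}|\leq B$, where $B=B(h,I,\rho)$.

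\begin{lem}\label{boole}
For all $t>0$,
\begin{align}
\label{b1}\MM(|F|>t)&\leq2\pi\,\E|F(z)|/t,\\
\label{b2}\MM\big([G]_j+Z_j(G)>t\big)&\leq C(d,h,I,\rho)L^{3d}/t .
\end{align}
\end{lem}
\begin{proof}
The function $\operatorname{Re}\frac F{F+it}$ is bounded, nonnegative and harmonic in the upper half-plane. It is at most $|F(z)|/t$ at $z$, and at least $1/2$ at real points where $|F|>t$. The Poisson kernel at $z$ is at least $1/(2\pi\eta)$ on $I$. This gives \eqref{b1}.

For real $e$ we have $F'=h\|(1-v)^{-1}Gf\|^2\geq c\|Gf\|^2$, because $v$ is bounded. Since $F$ increases between its poles,
\[
\int_I\frac{tF'}{F^2+t^2}\,de\leq\pi(|\Lambda|+1).
\]
Hence $\MM(|F|\leq t,\ F'>t^2|\Lambda|)\leq C/t$. With \eqref{b1} this yields $\MM(\|Gf\|>t|\Lambda|^{1/2})\leq C/t$. Now \eqref{b2} follows from Lemma \ref{flat}.
\end{proof}

\begin{thm}[{\bf General densities}]\label{general}
Let $h=|\mathfrak g(z)|$ and $\gamma=1/4$, and fix $L_0=L_0(d,r)$ large. Let $\mathcal E_\lambda$ be the set of $e\in I$ at which {\rm(\textbf{P1})} and {\rm(\textbf{P2})} hold. Then
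\[
\limsup_{\lambda\to\infty}|I\setminus\mathcal E_\lambda|\leq C(d,r)|I|\arg\mathfrak g(z).
\]
\end{thm}
\begin{proof}
We may assume $\arg\mathfrak g(z)\leq1/6$. The variables $w_x=D_x(z)^{-1}$ have mean $\mathfrak g(z)/h-1$, whose modulus is at most $\arg\mathfrak g(z)$. By Lemma \ref{hom},
\[
\E|F(z)|\leq\kappa_j:=2\arg\mathfrak g(z)+2BR_j^{-d/2}+2B^2\|K\|_{\ell^2}.
\]
So \eqref{b1} and Lemma \ref{flat} give $\MM(\Gamma_{j,L}(0)>t)\leq C\tau_j\kappa_jL^{5d+1}/t$ for all $t>0$. With $t_L$ as above, Markov's inequality in $e$ yields
\[
\frac{|I\setminus\mathcal E_\lambda|}{|I|}\leq\sum_{j\geq0}\sum_{L\in\mathcal S}L^{p+1}\MM(\Gamma_{j,L}(0)>t_L)\leq C(d,r)\sum_{j\geq0}\tau_j\kappa_j .
\]
It remains to apply Lemma \ref{kernel}(i),(ii).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}
The operator $T$ is bounded below. So for large $\lambda$ the operator $H$ has no spectrum below $-e_*\lambda$. In view of Theorems \ref{smooth} and \ref{general}, both results follow from the next one.

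\begin{thm}
Fix $h$, $\lambda$ and $I$ as in \S4.3. Let $\mathcal E\subset I$ be a Borel set on which {\rm(\textbf{P1})} and {\rm(\textbf{P2})} hold. Then $H$ is localized in $\lambda\mathcal E$.
\end{thm}

\begin{proof}
Constants may now depend on $\lambda$. Let $0\leq\alpha<d-r$ if $r<d$, and let $\alpha=0$ if $r=d$. Put $t_j=R_j^{-\alpha}(1+j)^{-2}$, so that $\tau_j\leq Ct_j$ by Lemma \ref{kernel}(iii).

Choose nondecreasing $L_j\in\mathcal S$ with $L_j\asymp(1+j)^{1/(10d)}$, and put $\ell_j=L_jR_j$. Let $G_j$ be the inverse of the restriction of $A_j$ to $\Lambda_{2\ell_j}$, and put
\[
X_j=L_j^{2d}\big([G_j]_j+Z_j(G_j)\big).
\]
By \eqref{b2}, $\MM(X_j>t)\leq C(1+j)^{1/2}/t$. Hence $\sum_j\big(X_j(1+j)^{-2}\big)^{3/4}$ has finite integral. Also $\sum_jL_j^{-p}<\infty$. By Theorem \ref{msa} and the Borel--Cantelli lemma, the following holds for $\MM$-almost every $(e,V)$ with $e\in\mathcal E$: there is $j_0$ such that
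\begin{align}\label{ae}
0\text{ is }(j,L_j)\text{-\textbf{good} for all }j\geq j_0,\qquad\sum_jX_j(1+j)^{-2}<\infty .
\end{align}
We may assume that the same holds for all translates of $V$.

{\bf Step 1: Construction of the Green's function.} Put $f_{j_0}=\delta_0$. Given $f_j$ supported in $\Lambda_{\ell_j}$, use goodness to write $f_j=A_j\varphi_j+g_j$, and set
\[
\Phi_j=\sum_{i=j_0}^j\varphi_i,\qquad f_{j+1}=g_j-K_{j+1}\Phi_j .
\]
Then $f_{j+1}$ is supported in $\Lambda_{\ell_{j+1}}$. By induction,
\begin{align}\label{ident}
g_j=\delta_0-A_j\Phi_j,\qquad f_{j+1}=\delta_0-A_{j+1}\Phi_j .
\end{align}

Let $u_j=\|f_j\|_{(j)}$. Since $\varphi_i=G_i(f_i-g_i)$, \eqref{pair2} gives
\[
u_{j+1}\leq b^{2N}L_j^{-M}u_j+Ct_{j+1}\sum_{i=j_0}^jX_iu_i .
\]
Here $L_j\to\infty$, the ratio $t_j/t_{j+1}$ is bounded, and $\sum_iX_it_i<\infty$. So for all large $j$,
\[
u_{j+1}/t_{j+1}\leq C'+\tfrac12\max_{i\leq j}u_i/t_i .
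\]
Hence $u_j=O(t_j)$. Using also \eqref{pair1} and \eqref{pair2}, we find a finite $\Xi$, a measurable function of $j_0$ and $(X_i)$, such that for $n\geq j_0$ and every $u$,
\begin{align}
\label{x1}\|f_n\|_{(n)}+\|g_n\|_{(n)}+\|K_n\Phi_{n-1}\|_{(n)}&\leq\Xi t_n,\\
\label{x2}\sum_{i=j_0}^n|\langle u,\varphi_i\rangle|&\leq\Xi R_n^{-d}\|u\|_{(n)} .
\end{align}

Moreover $\ell_i^\alpha\|\varphi_i\|\leq2\ell_i^\alpha Z_i(G_i)u_i=O(X_i(1+i)^{-2})$, which is summable by \eqref{ae}. So $\Phi=\lim\Phi_j$ exists in $\ell^2$ with weight $(1+|x|)^\alpha$. Letting $j\to\infty$ in \eqref{ident}, we get $(D+K)\Phi=\delta_0$ pointwise.

Put
\[
\psi=(1-K)\Phi=(1+D)\Phi-\delta_0 .
\]
Since $1-K=(1+mT)^{-1}$, the vector $\psi$ lies in the domain of $T$, and $mT\psi=K\Phi$. Also $v\psi=D\Phi-v_0\delta_0$. Adding these identities gives
\begin{align}\label{sol}
m(H-E)\psi=(1-v_0)\delta_0 ,
\end{align}
and $v_0\neq1$ almost surely. Finally $\sum_x(1+|x|)^\alpha|K(x)|\leq C\sum_jR_j^\alpha\tau_j<\infty$. So $\psi$ belongs to the same weighted space as $\Phi$.

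{\bf Step 2: The dual exponent.} Carry out Step 1 around a site $y$, and mark the resulting objects by a superscript $y$. For $n\geq n_0=\max(j_0,j_0^y)$ put
\[
c_n=\Phi_n(y)+\langle g_n,\Phi_n^y\rangle=\Phi_n(y)+\Phi_n^y(0)-\langle A_n\Phi_n,\Phi_n^y\rangle .
\]
Then $c_n\to\Phi(y)$, and $c_n=0$ whenever $4\ell_n<|y|_\infty$. By \eqref{ident}, for $n>n_0$,
\[
c_n-c_{n-1}=-\langle K_n\Phi_{n-1},\Phi_{n-1}^y\rangle+\langle f_n^y,\varphi_n\rangle+\langle g_n,\varphi_n^y\rangle .
\]
By \eqref{x1} and \eqref{x2} this is at most $3\Xi\,\Xi^yR_n^{-d}t_n$ in modulus. Hence, if $|y|_\infty>4\ell_{n_0}$,
\[
|\psi(y)|\leq3|1+D_y|\,\Xi\,\Xi^y\sum_{n:\,4\ell_n\geq|y|_\infty}R_n^{-d}t_n\leq C|1+D_y|\,\Xi\,\Xi^y\,|y|^{-d-\alpha}.
\]
The field $(D_y,\Xi^y,j_0^y)$ is stationary and finite. By the ergodic theorem, for each $\varepsilon>0$ we get $|\psi(y)|\leq|y|^{-d-\alpha+\varepsilon}$ outside a set of density zero. The function $\psi$ does not depend on $\alpha$. Letting $\alpha$ tend to $d-r$ along a sequence, we conclude that $\psi$ has dual decay.

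{\bf Step 3: Spectral averaging.} We follow Simon--Wolff \cite{SW86}. By \eqref{sol} and Fubini's theorem, for almost every $V$ there is a set $\mathcal E_V\subset\lambda\mathcal E$ of full Lebesgue measure in $\lambda\mathcal E$ with two properties. It contains no eigenvalue of $H$. For each $E\in\mathcal E_V$ there is $\psi_E$ with dual decay such that $(H-E)\psi_E=\delta_0$.

Let $H^t=H+t\langle\delta_0,\cdot\rangle\delta_0$, and let $\mu^t$ be its spectral measure at $\delta_0$. We use two standard facts about rank one perturbations \cite{SW86}:
\begin{itemize}
\item For $t\neq0$, the restriction of $\mu^t$ to $\{E:\int(E'-E)^{-2}d\mu^0(E')<\infty\}$ is pure point.
\item A fixed Lebesgue null set has $\mu^t$-measure zero for almost every $t$.
\end{itemize}
On $\mathcal E_V$ the integral in the first item equals $\|\psi_E\|^2$. So for almost every $t$, the restriction of $\mu^t$ to $\lambda\mathcal E$ is pure point and is carried by $\mathcal E_V$. If $H^t\varphi=E\varphi$ with $E\in\mathcal E_V$, then $\varphi=-t\varphi(0)\psi_E$. Thus these eigenvalues are simple and their eigenfunctions have dual decay.

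Since $V_0$ has a density and is independent of the other variables, the same conclusions hold almost surely for $H$ and its spectral measure at $\delta_0$. By translation invariance they hold at every site. This completes the proof.
\end{proof}

\appendix
\section{}
We collect the properties of the screened kernel.

\begin{lem}\label{kernel}
There are $m_0$, $L_1$ and $C$, depending only on $d,r,\gamma$, such that the following holds for $0<m\leq m_0$.
\begin{itemize}
\item[(i)] $\|K\|_{\ell^1}\leq\sum_j\tau_j\leq C$.
\item[(ii)] As $m\to0$, we have $\|K\|_{\ell^2}\to0$, and $\tau_j\to0$ for each fixed $j$.
\item[(iii)] $\tau_j\leq C_mR_j^{-(d-r)}$ if $r<d$, and $\tau_j\leq C_m(1+j)^{-2}$ if $r=d$. Here $C_m$ depends also on $m$.
\item[(iv)] For $L\geq L_1$, every admissible $K'$ satisfies $|K'(x,x')|\leq|K(x-x')|$ and $\|K'-\frac12\|\leq\frac12+\gamma$.
\end{itemize}
\end{lem}

\begin{proof}
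Let $a=d-r$. Write $|x|^{-r}=c\int_0^\infty t^{r/2-1}e^{-t|x|^2}dt$, and apply Poisson summation for $t\leq1$. For $k\in[-\pi,\pi]^d$ this gives
\[
\widehat T(k)=c'\Theta(k)+(\text{a smooth function}),\qquad\Theta(k)=\int_0^1t^{-1-a/2}e^{-|k|^2/4t}dt,
\]
with $c'>0$. Here $\Theta\asymp|k|^{-a}$ if $a>0$, and $\Theta\asymp\log(2+1/|k|)$ if $a=0$. Also $|\partial^\beta\widehat T|\leq C_\beta|k|^{-a-|\beta|}$ for $|\beta|\geq1$.

For small $m$ we therefore have $1+m\widehat T\asymp1+m\Theta$ and $-Cm\leq\widehat K\leq1$. Since $|k|^{-a}\leq C\Theta$, the chain rule gives
\[
|\partial^\beta\widehat K(k)|\leq C_\beta\sigma_i|k|^{-|\beta|}\qquad\text{for }|k|\asymp2^{-i},\ i\geq0,\ |\beta|\geq1,
\]
where
\[
\sigma_i=\frac{m2^{ia}}{(1+m2^{ia})^2}\quad(a>0),\qquad\sigma_i=\frac m{(1+mi)^2}\quad(a=0).
\]
In both cases $\sum_i\sigma_i\leq C$.

The Fourier transform of $x_nK(x)$ is $i\partial_n\widehat K$. Decompose it smoothly and dyadically in $|k|$, and integrate by parts. For every $\beta$ and every $n'$ we obtain
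\[
|\nabla^\beta(x_nK)(x)|\leq C_{\beta,n'}\sum_i\sigma_i2^{-i(d-1+|\beta|)}(1+2^{-i}|x|)^{-n'} .
\]
Now choose $n$ with $|x_n|=|x|_\infty$, divide by $x_n$, and use $d\geq2$. For $|\beta|\leq2N$ and $|x|\geq C$,
\[
|\nabla^\beta K(x)|\leq C|x|^{-d-|\beta|}\sum_i\sigma_i\min\big\{2^{-i}|x|,\ (2^i/|x|)^{2d}\big\}.
\]
In addition, $|K(x)|\leq C\|\widehat K\|_{L^1}\leq Cm$ for all $x$. For $j\geq1$ the kernel $K_j$ is supported where $|x|\asymp R_j$. Hence
\[
\tau_j\leq Cm\mathbf 1_{j\leq C}+C\sum_i\sigma_i\min\big\{2^{-i}R_j,\ (2^i/R_j)^{2d}\big\}.
\]
This proves (i) and (iii). Statement (ii) follows from $|K(x)|\leq Cm$ and (i).

We turn to (iv). The bound on the entries holds because $\phi$ and $\chi$ take values in $[0,1]$. The operator $K_{\leq j}-\frac12$ is the average, against $\check\phi(k)dk$, of unitary conjugates of $K-\frac12$. So for small $m$,
\[
\|K_{\leq j}-\tfrac12\|\leq(1+\gamma/4)(\tfrac12+Cm)\leq\tfrac12+\gamma/2 .
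\]
This also holds for $j=-1$.

Finally, let $\chi'=(1-\chi^2)^{1/2}=\sin\vartheta((\cdot-y)/\ell')$. The operator $\chi K_{\leq j}\chi+\chi'K_{\leq j-1}\chi'$ satisfies the same norm bound, since $\chi^2+\chi'^2=1$. It differs from $K_{\leq j-1}+\widetilde K$ by the kernel
\[
K_{\leq j-1}(x-x')\big(1-\chi(x)\chi(x')-\chi'(x)\chi'(x')\big).
\]
The last factor is $O(|x-x'|^2/\ell'^2)$, and this is $O(L^{-2})$ on the support of $K_{\leq j-1}$. By (i), the difference has norm at most $\gamma/2$ when $L\geq L_1$. Restriction to a cube preserves these bounds.
\end{proof}

\end{document}
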